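\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\Kos}{\mathrm{Kos}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\ep}{\epsilon}

\begin{document}
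\setcounter{tocdepth}{1}

\title[Triply graded homology and Markov traces]{Triply graded homology and the classification of Markov traces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a categorical form of Ocneanu's uniqueness theorem. Every homotopy coherent trace of finite type on Soergel bimodules which satisfies the Markov move, even just for unknots, is an iterated extension of summands of Hochschild homology. Hence there is a spectral sequence from triply graded homology to every link homology of this kind. We deduce axiomatic characterizations of triply graded homology and of $\gl_N$ homology, and we classify the traces which also have a K\"unneth formula. The finite-dimensional ones among these are those of Khovanov--Rozansky and of Cautis.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{J} Jones obtained the HOMFLY polynomial from Ocneanu's theorem that the Hecke algebras carry exactly one normalized Markov trace for each value of a parameter. Thus any link invariant defined by a Markov trace on these algebras is a specialization of the HOMFLY polynomial. Khovanov and Rozansky \cite{KR2,K} categorified the existence half of this theorem, with Soergel bimodules in place of the Hecke algebra and Hochschild homology in place of the trace. In this paper we categorify the other half.

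Uniqueness cannot hold literally. The $\gl_N$ homology of \cite{KR1} is obtained from triply graded homology by a spectral sequence \cite{Ra} rather than by a regrading. Moreover, Cautis \cite{C} found a second differential, which leads to a different categorification of the same polynomial. We determine what else can happen.

By a trace we mean a homotopy coherent trace on complexes of Soergel bimodules over $\C$, valued in complexes of graded vector spaces and subject to a finiteness condition. It is Markov if it is naturally invariant under stabilization, up to a grading shift. It is weakly Markov if it merely takes the expected values on the unknots $\sigma_1^{\pm1} \cdots \sigma_{n-1}^{\pm1}$. The definitions are in Section \ref{sec:markov}. We prove three results.
\begin{itemize}
\item \emph{Universality} (Theorem \ref{thm:universal}). Every weakly Markov trace is an iterated extension of shifted summands of Hochschild homology. So a spectral sequence starting from copies of triply graded homology converges to it, for all links. For a knot $L$ there is also one starting from the reduced triply graded homology of $L$ tensored with the homology of the unknot.
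\item \emph{Uniqueness} (Theorem \ref{thm:unique}). Triply graded homology and $\gl_N$ homology are each determined, among Markov traces, by the homology of the unknot and the shift in the Markov move.
\item \emph{Classification} (Theorem \ref{thm:class}). The nonzero weakly Markov traces with a K\"unneth formula are the regradings of triply graded homology together with two traces $\tau^\pm_f$ for each monomial $f = x^my^k \ne 1$. The finite-dimensional ones are $\gl_N$ homology, which is $\tau^+_{x^N}$, and the homology of Cautis, which is $\tau^-_{x^N}$. Every trace in the list except $\tau^-_{x^N}$ is Markov.
\end{itemize}

Here is how the argument goes. In the universal trace of the Soergel category, the Koszul complex of $x_1, \dots, x_n$ splits into summands $K^\lambda$ indexed by partitions. By Koszul duality, the values of a trace on the $K^\lambda$ are its Jordan--H\"older multiplicities (Section \ref{sec:koszul}). On the other hand, each unknot $\sigma_1^{\pm1} \cdots \sigma_{n-1}^{\pm1}$ is a direct sum of reduced versions of the $K^\lambda$, exactly one of which is indexed by a hook. Comparing two such unknots shows that a weakly Markov trace kills all the other summands. The composition factors which remain are those of Hochschild homology (Section \ref{sec:universal}). The other two theorems come from analyzing how these factors can be glued.

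We now recall the closest earlier work. Markov 2-traces were introduced by Rouquier \cite{Rou}, who asked for a homotopical form of the Markov condition having a universal solution. That one triply graded theory should govern the doubly graded ones was proposed in \cite{DGR}. Spectral sequences were constructed for particular theories in \cite{Ra,C,RW,QRS,BPRW}. Queffelec, Rose and Sartori \cite{QRS} attach an invariant of annular links to any super vector space with an endomorphism, and show that three choices give the triply graded, $\gl_N$ and Cautis homologies. Our theorems supply a converse. Mackaay and Webster \cite{MW} compare constructions of $\gl_N$ homology by a different method, categorical skew Howe duality. Oblomkov and Rozansky \cite{OR} attach link homologies to the monomials $x^my^k$ using matrix factorizations, as anticipated in \cite{GGS}. The traces $\tau^+_f$ are modelled on these, although we do not compare the two constructions.

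We rely on two results: the computation of the derived horizontal trace by Gorsky, Hogancamp and Wedrich \cite{GHW}, and the computation of the annular invariants of Coxeter braids by Gorsky and Wedrich \cite{GW}. Formality of the endomorphisms of the Koszul complex is also in \cite{GHW}. Propositions \ref{prop:koszul} and \ref{prop:smash} are versions of the Koszul duality and formality of Ho and Li \cite{HL}; we prove them directly because we need compatibility with adding strands. The relation between Hochschild homology and hooks appears in \cite{GHW,BT,Tri}.

\section{Background: Soergel bimodules and their traces}\label{sec:background}

\subsection{Notation}
We work over $\C$. Vector spaces have three gradings and degrees are written as monomials $t^iq^ja^k$. Here $t$ is the cohomological degree, $q$ is the internal degree of Soergel bimodules and $a$ is a spare grading, which a doubly graded theory does not use. We write $dM$ for $M$ shifted by the degree $d$ and extend this to sums of degrees. We set
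$$v := t^{-1}q \quad \text{and} \quad \text{level of } t^iq^ja^k := i+j.$$
Thus $v$ has level zero and differentials raise the level by one.

We work in the $\infty$-category of graded dg categories. Tensor products and $\Hom$ of dg modules are derived, and $H$ denotes cohomology. A filtration of $Z$ is a finite sequence of maps $0 \to Z_1 \to \dots \to Z_m = Z$, and its subquotients are the cones of these maps.

The irreducible representations of $S_n$ are denoted $L_\lambda$ and the reflection representation is $\fh$. We write $[r]$ for the hook $(n-r,1^r)$, so that $L_{[r]} = \Lambda^r \fh$.

\subsection{Soergel bimodules}
Let $R = R_n = \C[x_1, \dots, x_n]$ with $\deg x_i = q$ (half the usual grading) and let $B_i = R \otimes_{R^{s_i}} R$. We denote by $\sS_n$ the monoidal dg category of bounded complexes of Soergel bimodules, with unit $\one = \one_n$. The Rouquier complexes
$$T_i = [B_i \to R] \quad \text{and} \quad T_i^{-1} = [R \to q^{-1}B_i]$$
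have $R$ in cohomological degree zero and define a complex $T_\beta$ for each braid $\beta$. The left and right actions of $R$ on $T_\beta$ are homotopic after twisting by the permutation of $\beta$. There is an exact triangle
\begin{equation}\label{eq:skein}
vT_i^{-1} \to \Cone(x_i - x_{i+1}: qR \to R) \to T_i
\end{equation}
whose second map is the identity in cohomological degree zero.

Let $z = \frac1n \sum x_i$ and let $\bar R \subset R$ be generated by the $x_i - x_j$. Replacing $R$ by $\bar R$ gives the reduced category $\bar\sS_n$, and $\sS_n \cong \bar\sS_n \otimes \sS_1$. We write $j = (\cdot) \otimes \C[z] : \bar\sS_n \to \sS_n$. Then $T_\beta = j \bar T_\beta$ and $z$ acts as an endomorphism of the functor $j$. A bar always indicates the reduced version.

\subsection{The horizontal trace}
Let $\Tr: \sS_n \to \sT_n$ be the derived horizontal trace, closed under cones and summands \cite{GHW,HL}. This is the Hochschild homology of the monoidal category $\sS_n$. It is functorial for monoidal functors and compatible with tensor products.

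\begin{Theorem}[{\cite[Theorems 1.3 and 1.8]{GHW}}]\label{thm:GHW}
The functor $\Hom(\Tr \one, \cdot)$ identifies $\sT_n$ with perfect right dg modules over $A_n := \End(\Tr \one)$. Moreover
$$H(A_n) \cong (R \otimes \Lambda[\theta_1, \dots, \theta_n]) \rtimes S_n, \qquad \deg \theta_i = v,$$
where the first factor is the Hochschild homology of $R$.
\end{Theorem}

The same holds for $\bar\sT_n$, with $n-1$ variables of each kind. Indeed, the second statement is proved in \cite{GHW} for any realization, and the first follows by applying the monoidal functor $\sS_n \to \bar\sS_n$ which sets $z = 0$. Signs are chosen so that $\Tr B_i$ is a sum of two shifted copies of the image of $\frac12(1-s_i)$.

Let $A^0_n = H^0(A_n) = R \rtimes S_n$. For $Z \in \sT_n$ put
$$h(Z) := H(Z \otimes_{A_n} A_n^0) \quad \text{and} \quad h_\lambda(Z) := h(Z) \otimes_{\C[S_n]} L_\lambda,$$
and likewise for $\bar\sT_n$. The $A_n^0$-module $h(Z)$ is finitely generated. We often omit $\Tr$ from the notation. For $X \in \sS_n$ the complex $\Tr X \otimes_{A_n} A^0_n$ is the underived horizontal trace applied to each term of $X$. This is the annular complex of \cite{QRS,GW}.

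For $\ep \in \{\pm1\}^{n-1}$ let $T_\ep = T_1^{\ep_1} \cdots T_{n-1}^{\ep_{n-1}}$ and let $r(\ep)$ be the number of entries $-1$. Let $m_{\ep\lambda}$ be the number of standard tableaux of shape $\lambda$ with descent set $\{i : \ep_i = -1\}$. The representation $\bigoplus_\lambda L_\lambda^{\oplus m_{\ep\lambda}}$ is the ribbon representation attached to $\ep$ \cite[Section 7.23]{St}.

\begin{Theorem}[{\cite[Theorem 1.13]{GW}}]\label{thm:GW}
The module $h(\bar T_\ep)$ lies in a single degree and is the ribbon representation attached to $\ep$.
\end{Theorem}

In \cite{GW} the annular complex of $T_\ep$ is identified, up to a shift, with the ribbon summand of the Koszul complex of the $x_i - x_{i+1}$. The statement above results by setting $z=0$ and taking cohomology.

\subsection{Markov traces}\label{sec:markov}
A \emph{trace} on $\sS_n$ is a graded dg functor from $\sT_n$ to complexes of vector spaces whose value on $\one$ has finitely generated cohomology over $R$. By Theorem \ref{thm:GHW} it has the form $(\cdot) \otimes_{A_n} M$ for a left dg module $M$. We identify traces with such modules.

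A trace $\tau$ will usually mean a sequence of traces $\tau_n$ on $\sS_n$ for $n \ge 1$. We write $M_n = \tau_n(\one)$, $\sH_\tau(X) = H(\tau_n(X))$ and $\sH_\tau(\bigcirc) = H(M_1)$. Each $\sH_\tau(X)$ is finite-dimensional in every degree and has levels bounded below. Fix a degree $u$.
\begin{itemize}
\item $\tau$ is \emph{Markov} with parameter $u$ if there are isomorphisms
$$\sH_\tau((X \boxtimes \one_1)T_n) \cong \sH_\tau(X), \qquad v\,\sH_\tau((X \boxtimes \one_1)T_n^{-1}) \cong u\,\sH_\tau(X)$$
which are natural in $X \in \sS_n$ for maps of all degrees. In particular they are $R_n$-linear.
\item $\tau$ is \emph{weakly Markov} with parameter $u$ if for all $n$ and $\ep$
$$v^{r(\ep)} \sH_\tau(T_\ep) \cong u^{r(\ep)} \sH_\tau(\bigcirc) \quad \text{as graded $\C[z]$-modules.}$$
\item $\tau$ is \emph{multiplicative} if $\tau_{n+m}(X \boxtimes Y) \cong \tau_n(X) \otimes \tau_m(Y)$ as traces on $\sS_n \otimes \sS_m$.
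\end{itemize}
No compatibility between these isomorphisms is required. A shift $d$ in the positive Markov move can be removed by replacing $\tau_n$ with $d^{-n}\tau_n$, so nothing is lost by our normalization. A Markov trace defines a link invariant up to an explicit shift. It is also weakly Markov, because $x_1$ and $z$ act in the same way on $\sH_\tau(T_\ep)$.

Suppose $F$ is an additive functor on Soergel bimodules with natural isomorphisms $F(XY) \cong F(YX)$ compatible with products. Then $F$ factors through the underived horizontal trace, so $F(\one)$ is an $A_n^0$-module. The corresponding trace is $F$ applied termwise. The known examples arise in this way \cite{QRS,GW}.
\begin{enumerate}
\item Hochschild cohomology $\HH$ (a shift of Hochschild homology) is a multiplicative Markov trace with $u = aq^{-1}$ \cite{K,Rou}. It has $M_n = R \otimes \Lambda[\eta_1, \dots, \eta_n]$, where $\eta_i = \partial_{x_i}$ has degree $u$. We write $\sH(X)$ for the resulting triply graded homology.
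\item The module $Q_n = R/(x_1^N, \dots, x_n^N)$, with the permutation action, gives $\gl_N$ homology. Here $u = t^{-1}q^N$.
\item The complex $R \otimes \Lambda[\eta]$ with differential $\sum x_i^N \eta_i$ gives the homology of \cite[Section 6]{C}, also called symmetric $\gl_N$ homology \cite{RW}. It is quasi-isomorphic to a shift of $Q_n \otimes \mathrm{sgn}$. Here $u = \deg \eta_i = tq^{-N}$.
\end{enumerate}

\section{The Koszul complex}\label{sec:koszul}

Let $\Kos$ be the Koszul resolution of the $R$-module $\C$, viewed as a complex of copies of $\one$. Put $K := \Tr \Kos = \Kos \otimes_R A$, where we drop the index $n$. Then $h(K) = \C[S_n]$ lies in the trivial degree. Lemma \ref{lem:top} and Propositions \ref{prop:filt} and \ref{prop:koszul} hold, with the same proofs, for $\bar\sS_n$ and for tensor products of the categories $\sS_n$.

\subsection{Filtering objects}

\begin{Lemma}\label{lem:top}
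Let $Z \in \sT$ and suppose that $h(Z)$ is finite-dimensional.
\begin{enumerate}
\item If $h(Z) = 0$ then $Z = 0$.
\item $H\Hom(K,Z)$ is finite-dimensional and occupies only levels occupied by $h(Z)$.
\item The map $H\Hom(K,Z) \to h(Z)$, $\phi \mapsto h(\phi)(1)$, is onto in the top level of $h(Z)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Truncation filters $A$ with subquotients $H^{-i}(A)$. These are free over $A^0$ on monomials in the $\theta$'s. So the complex $Z = Z \otimes_A A$ has a filtration with last subquotient $Z \otimes_A A^0$, in which the cohomology of each subquotient is a finite sum of copies of $h(Z)$ shifted by powers of $v$. This proves (1).

Next, $\Hom(K,Z) = \Hom_R(\Kos, Z)$ is filtered by copies of $Z$ shifted by powers of $v$, and the last of these is evaluation at $1$. Since $v$ has level zero we obtain (2). For the same reason the fibre of $\Hom(K,Z) \to Z \otimes_A A^0$ has no cohomology above the top level of $h(Z)$. This gives (3).
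\end{proof}

Let $\sE = \sE_n := H\End(K)$. By the Lemma it is finite-dimensional, lies in level zero and maps onto $\End_{A^0}(h(K)) = \C[S_n]$. If $\phi$ has trivial degree and lies in the kernel, then $1 - \phi$ is invertible by part (1). So the kernel is the radical of $\sE$, and the simple graded $\sE$-modules are the shifts of the $L_\lambda$. Lifting idempotents we obtain
$$K \cong \bigoplus_\lambda (K^\lambda)^{\oplus \dim L_\lambda} \quad \text{with} \quad h(K^\lambda) = L_\lambda.$$

\begin{Proposition}\label{prop:filt}
If $h(Z)$ is finite-dimensional then $Z$ has a filtration, indexed by levels $p$, with subquotients $\bigoplus_\lambda h_\lambda(Z)_p \otimes K^\lambda$. Here $h_\lambda(Z)_p$ is the part in level $p$.
\end{Proposition}
\begin{proof}
Let $p$ be the top level. Then $h(Z)_p$ is killed by the polynomial variables, so it is a direct sum of shifted modules $L_\lambda$. Each summand is the image of a map from $h(K)$ which factors through $h(K^\lambda)$. By Lemma \ref{lem:top}(3) this map is induced by a map $K \to Z$, which we restrict to $K^\lambda$. Together these give a map $\bigoplus_\lambda h_\lambda(Z)_p \otimes K^\lambda \to Z$ whose cone $Z'$ has $h(Z') = h(Z)/h(Z)_p$. We conclude by induction and Lemma \ref{lem:top}(1).
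\end{proof}

\begin{Corollary}\label{cor:coxeter}
We have $v^{r(\ep)} \Tr \bar T_\ep \cong \bigoplus_\lambda (\bar K^\lambda)^{\oplus m_{\ep\lambda}}$. Moreover, $K^\lambda$ is the cone of $z$ on $j\bar K^\lambda$.
\end{Corollary}
\begin{proof}
By (\ref{eq:skein}) the reduced Koszul complex has a filtration with subquotients $v^{r(\ep)} \bar T_\ep$. By Theorem \ref{thm:GW} we have $\sum_\ep \dim h(\bar T_\ep) = n! = \dim h(\bar K)$. So all connecting maps vanish on $h$, and each $v^{r(\ep)} h(\bar T_\ep)$ lies in the trivial degree. The first claim now follows from Proposition \ref{prop:filt}. So does the second, since $h(j \bar K^\lambda) = L_\lambda \otimes \C[z]$.
\end{proof}

\subsection{Filtering traces}

Truncation with respect to the level gives a functorial quasi-isomorphism between $\End(K)$ and $\sE$. Let $D(\sE)$ be the category of dg $\sE$-modules with finite-dimensional cohomology. These can also be truncated by level. Up to sign conventions, $D(\sE)$ is the bounded derived category of graded $\sE$-modules, with the level as cohomological degree.

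\begin{Proposition}\label{prop:koszul}
The functor $M \mapsto K \otimes_A M$ is an equivalence from traces on $\sS_n$ to $D(\sE_n)$. It takes $P_\lambda := A^0 \otimes_{\C[S_n]} L_\lambda$ to $L_\lambda$. It takes restriction to $\sS_k \otimes \sS_{n-k}$ to restriction along $\sE_k \otimes \sE_{n-k} \to \sE_n$.
\end{Proposition}
\begin{proof}
Fix a trace $M$. For any left module $M'$ let $C(M')$ be the cone of
$$\Hom_A(M',M) \to \Hom_\sE(K \otimes_A M', K \otimes_A M).$$
If $M'$ is the dual $K^\vee = A \otimes_R \Kos^\vee$ of $K$, then both sides are $K \otimes_A M$. Hence $\Kos \otimes_R C(A) = C(K^\vee)$ is acyclic. Now $H(M)$ and $\Ext_\sE(K, K \otimes_A M)$ have levels bounded below, so $H(C(A))$ does too. Since each $x_i$ raises the level, Nakayama's lemma shows that $C(A)$ is acyclic. As $C$ takes colimits to limits, it vanishes identically. Thus the functor is fully faithful.

We have $K \otimes_A P_\lambda = \Kos \otimes L_\lambda \simeq L_\lambda$. Every object of $D(\sE)$ has a filtration by simple modules, so the functor is essentially surjective. The last claim holds because the Koszul complex on $n$ variables is the product of those on $k$ and $n-k$ variables.
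\end{proof}

For a trace $\tau$ we write $\sN_n := \tau_n(K) \in D(\sE_n)$. The graded multiplicity of $L_\lambda$ in $H(\sN_n)$ is $\sH_\tau(K^\lambda)$. We also put
$$V := H(\sN_1) = H(\Cone(x: qM_1 \to M_1)).$$
This finite-dimensional space depends only on the $\C[x]$-module $\sH_\tau(\bigcirc)$. Note that the homology defined by the trace $P_\lambda$ is $h_\lambda$.

\section{Universality}\label{sec:universal}

Triply graded homology has two familiar reductions. The first is $\sH'(X)$, defined by $\sH(X) \cong (1 + aq^{-1})\sH'(X)$. The second, for the closure $L$ of a braid $\beta$, is $\bar\sH(L)$, defined by $\sH'(T_\beta) \cong \bar\sH(L) \otimes \C[z]$. We keep the overall shift determined by $\beta$. A subscript $u$ indicates the regrading which replaces $a$ by $qu$.

\begin{Theorem}\label{thm:universal}
Let $\tau$ be a weakly Markov trace with parameter $u$.
\begin{enumerate}
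\item The trace $\tau_n$ has a filtration whose subquotients are shifts of the summands $P_{[r]}$ of $\HH$, with $P_{[r]}$ occurring with graded multiplicity $u^rV$. Consequently there is a spectral sequence, natural in $X \in \sS_n$,
$$\sH'(X)_u \otimes V \ \Longrightarrow\ \sH_\tau(X).$$
\item If the closure of $\beta$ is a knot $L$ then there is a spectral sequence
$$\bar\sH(L)_u \otimes \sH_\tau(\bigcirc) \ \Longrightarrow\ \sH_\tau(T_\beta).$$
\end{enumerate}
\end{Theorem}

\begin{Remark}
In particular, a map of complexes which is an isomorphism on triply graded homology is an isomorphism on every $\sH_\tau$. For knots we obtain
$$\dim \sH_\tau(T_\beta) \le \dim \bar\sH(L) \cdot \dim \sH_\tau(\bigcirc).$$
In the three examples of Section \ref{sec:markov} we have $V = 1+u$, so the first spectral sequence starts at $\sH(X)_u$ itself.

Part (1) also covers the links of \cite{C} coloured by one part partitions $(k_1), \dots, (k_p)$. Extending scalars on both sides turns the complex of such a braid into an object $X$ of $\sS_{k_1 + \dots + k_p}$, and $\sH(X)$ is a sum of $\prod k_i!$ shifted copies of the coloured homology.
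\end{Remark}

The proof rests on the following vanishing statement.

\begin{Lemma}\label{lem:hook}
Let $\tau$ be weakly Markov. If $\lambda$ is not a hook then $\sH_\tau(j \bar K^\lambda) = 0$. Moreover $\sH_\tau(j \bar K^{[r]}) \cong u^r \sH_\tau(\bigcirc)$ as $\C[z]$-modules. Hence the composition factors of $H(\sN_n)$ are
\begin{equation}\label{eq:hooks}
V \otimes \bigoplus_{r=0}^{n-1} u^r \Lambda^r \fh.
\end{equation}
\end{Lemma}
\begin{proof}
The only standard tableau with descent set $\{n-r, \dots, n-1\}$ has shape $[r]$. For the corresponding $\ep$, Corollary \ref{cor:coxeter} gives $j\bar K^{[r]} \cong v^r \Tr T_\ep$. This proves the claim for hooks.

Now take any $\ep$ and let $r = r(\ep)$. A tableau of hook shape is determined by its descent set, and every descent set occurs. So $m_{\ep,[r]} = 1$ and no other hook has $m_{\ep\lambda} \ne 0$. Applying $\tau_n$ to Corollary \ref{cor:coxeter} gives
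$$u^r \sH_\tau(\bigcirc) \ \cong\ u^r \sH_\tau(\bigcirc) \oplus \bigoplus_{\lambda \text{ not a hook}} \sH_\tau(j\bar K^\lambda)^{\oplus m_{\ep\lambda}}.$$
Both sides are finite-dimensional in each degree, so the last sum vanishes. Every $\lambda$ has $m_{\ep\lambda} > 0$ for some $\ep$, which proves the first claim. Taking the cone of $z$ gives (\ref{eq:hooks}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:universal}]
First apply Lemma \ref{lem:hook} to $\HH$. The $A^0$-module $\HH(\one)$ is free over $R$, hence projective, hence a sum of shifts of the $P_\lambda$. The multiplicities are given by (\ref{eq:hooks}) with $V = 1 + aq^{-1}$. Therefore
\begin{equation}\label{eq:HH}
\HH \cong (1 + aq^{-1}) \bigoplus_r (aq^{-1})^r P_{[r]}.
\end{equation}
It follows that $\sH'(X)_u = \bigoplus_r u^r h_{[r]}(X)$ and $\bar\sH(L)_u = \bigoplus_r u^r h_{[r]}(\bar T_\beta)$.

For (1), truncate $\sN_n$ by level and refine using composition series. This gives a filtration of $\sN_n$ with subquotients (\ref{eq:hooks}). By Proposition \ref{prop:koszul} it corresponds to the required filtration of $\tau_n$. Evaluating on $X$ gives the spectral sequence.

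For (2) we first check that $h(\bar T_\beta)$ is finite-dimensional. The ring $\bar R$ acts on $\bar T_\beta$ from both sides, and the two actions agree on the trace. They also agree up to homotopy after twisting by an $n$-cycle. Since an $n$-cycle has no invariants in $\fh$, the augmentation ideal of $\bar R$ acts by zero on $h(\bar T_\beta)$. Symmetric polynomials commute with all Soergel bimodules, so on $\bar R^{S_n}$ this action coincides with the one through $\bar A^0$. As $h(\bar T_\beta)$ is finitely generated over $\bar R^{S_n}$, it is finite-dimensional.

Now apply $\tau_n \circ j$ to the filtration of $\Tr \bar T_\beta$ given by Proposition \ref{prop:filt}. By Lemma \ref{lem:hook} the subquotients have total cohomology $\bigoplus_r h_{[r]}(\bar T_\beta) \otimes u^r \sH_\tau(\bigcirc)$. This is $\bar\sH(L)_u \otimes \sH_\tau(\bigcirc)$.
\end{proof}

\section{Uniqueness}\label{sec:unique}

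No K\"unneth formula is assumed in this section.

\begin{Theorem}\label{thm:unique}
Let $\tau$ be a trace and consider $\sH_\tau(\bigcirc)$ as a graded $\C[x]$-module.
\begin{enumerate}
\item If $\tau$ is weakly Markov with $u = aq^{-1}$ and $\sH_\tau(\bigcirc) \cong (1+u)\C[x]$, then $\tau \cong \HH$.
\item If $\tau$ is Markov with $u = t^{-1}q^N$ and $\sH_\tau(\bigcirc) \cong \C[x]/(x^N)$, then $\tau$ is isomorphic to the trace which defines $\gl_N$ homology.
\end{enumerate}
\end{Theorem}

For the second part we need an elementary fact about polynomials.

\begin{Lemma}\label{lem:poly}
Fix $N \ge 1$. For each $n \ge 1$ let $U_n \subset R_n$ be an $S_n$-stable space of forms of degree $N$ which is a quotient of the permutation representation. Suppose that $U_1 \ne 0$ and that $x_{n+1} \mapsto x_n$ maps $U_{n+1}$ onto $U_n$. Then $U_n$ is the span of $x_1^N, \dots, x_n^N$.
\end{Lemma}
\begin{proof}
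By symmetry, every identification of variables maps $U_n$ onto the corresponding smaller space. Choose $m$ with $\binom{m}{d} > m+2$ for $2 \le d \le N+1$, and take $n \ge m(N+1)+2$. The space $U_n$ is spanned by the orbit of one polynomial $F(x_1, p_1, \dots, p_N)$, where the $p_r$ are the power sums in $x_2, \dots, x_n$.

Let $U \subset \C[z_0, \dots, z_m]$ be obtained from $U_{m+2}$ by setting the last variable to zero. It is stable under permutations and has dimension at most $m+2$. Choose $n_1, \dots, n_m$ between $1$ and $N+1$. Set $x_1 = z_0$, set $n_i$ of the other variables equal to $z_i$, and set the rest to zero. This shows that
$$F\Big(z_0, \sum_i n_i z_i, \dots, \sum_i n_i z_i^N\Big) \in U.$$
The left side is a polynomial of degree at most $N$ in the $n_i$, so all its coefficients lie in $U$.

Let $d$ be the total degree of $F$ in the $p_r$. For $0 < i_1 < \dots < i_d$ the coefficient of $n_{i_1} \cdots n_{i_d}$ is nonzero. Among $z_1, \dots, z_m$, each of its monomials involves exactly $z_{i_1}, \dots, z_{i_d}$. Thus $\binom{m}{d} \le \dim U$, which forces $d \le 1$. So
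$$F = c_0 x_1^N + \sum_{r=1}^N c_r x_1^{N-r} p_r,$$
and $U$ contains $\sum_{r \ge 1} c_r z_i^{N-r} z_k^r$ for all $i < k$. If $c_r \ne 0$ for some $0 < r < N$ then these polynomials are linearly independent, which is impossible.

Hence $U_n$ lies in the span of the $x_i^N$ for large $n$, and therefore for all $n$. Since $U_n$ maps onto $U_1$, averaging shows that it contains $\sum x_i^N$. The image of the same element of $U_{n+1}$ is $\sum x_i^N + x_n^N$. So $x_n^N \in U_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
In both cases $V = 1 + u$.

(1) The module $M_n$ is the direct sum of its parts of fixed $a$-degree. By Theorem \ref{thm:universal} each part is an extension of modules $P_{[r]}$ placed in cohomological degree zero. It is therefore an ordinary $A^0$-module. The extension splits because the $P_{[r]}$ are projective. Now compare with (\ref{eq:HH}).

(2) By (\ref{eq:hooks}) the cohomology of $\Kos \otimes_R M_n$ is $\bigoplus_i u^i \Lambda^i \C^n$. So $H(M_n)$ lies in cohomological degrees $\le 0$, and $H^0(M_n) = R/I_n$ for an $S_n$-stable ideal $I_n$. The map
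$$q^N \C^n = H^{-1}(\Kos \otimes_R M_n) \to \Tor_1^R(\C, R/I_n)$$
is onto. Hence $I_n$ is generated by a space $U_n$ of forms of degree $N$ which is a quotient of $\C^n$.

Let $C$ be the cone of $\alpha = x_n - x_{n+1}$ on $M_{n+1}$. The triangle (\ref{eq:skein}) and the Markov property for $X = \one_n$ give a long exact sequence of $R_n$-modules
\begin{equation}\label{eq:les}
\dots \to uH(M_n) \to H(C) \to H(M_n) \to \cdots.
\end{equation}
In degree zero it says that $R_{n+1}/(I_{n+1}, \alpha) \cong R_n/I_n$. So Lemma \ref{lem:poly} applies, and $H^0(M_n) = Q_n$ for all $n$.

It remains to show that $M_n$ has no other cohomology. This holds for $n=1$; assume it for $n$. Then $H(C) \cong Q_n \oplus uQ_n$ by (\ref{eq:les}). Ignoring internal shifts, there are exact sequences
$$0 \to H^{-i}(M_{n+1})/\alpha \to H^{-i}(C) \to \ker\big(\alpha \text{ on } H^{-i+1}(M_{n+1})\big) \to 0.$$
For $i \ge 2$ the middle term vanishes. For $i=1$ it has dimension $N^n$. So does the right term, since the kernel and cokernel of $\alpha$ on $Q_{n+1}$ have equal dimension. Thus the left term vanishes for all $i \ge 1$, and Nakayama's lemma gives $M_{n+1} \simeq Q_{n+1}$.
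\end{proof}

\section{Multiplicative traces}\label{sec:class}

\subsection{The algebra $\sE_n$}
By the Hochschild--Kostant--Rosenberg theorem $A_1 \simeq \C[x] \otimes \Lambda[\theta]$. Hence $\sE_1 = \Lambda[\xi,\theta]$ with $\deg \xi = v^{-1}$. Put $\Lambda_n := \sE_1^{\otimes n}$.

\begin{Proposition}\label{prop:smash}
The maps $\Lambda_n \to \sE_n$ extend to isomorphisms $\Lambda_n \rtimes S_n \cong \sE_n$ compatible with the projections to $\C[S_n]$. They can be chosen so that $\sE_n \otimes \sE_1 \to \sE_{n+1}$ is the standard inclusion. The map $\sE_n \otimes \sE_m \to \sE_{n+m}$ is then conjugate to the standard inclusion.
\end{Proposition}
\begin{proof}
Let $\Gamma$ be the group of units $g \in \sE_n$ of trivial degree which project to some $w \in S_n$ and satisfy $g\phi g^{-1} = w(\phi)$ for all $\phi \in \Lambda_n$. We claim that $\Gamma \to S_n$ is onto.

The category $\sS_1^{\otimes n}$ of perfect $R$-modules is generated by its unit. So a monoidal functor from it to $\sS_n$ is determined by the induced map of $E_2$-algebras $R \to \End(\one)$ \cite[Sections 4.8.5 and 7.1.2]{Lu}. Since $\End(\one) = R$ lies in cohomological degree zero, this is just a ring map. Conjugation by $T_i$ acts on $\End(\one)$ by $s_i$. Hence, if $\iota: \sS_1^{\otimes n} \to \sS_n$ is the inclusion, then $T_i \iota(\cdot) T_i^{-1} \cong \iota \circ s_i$ as monoidal functors.

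Inner automorphisms act trivially on Hochschild homology. Thus $\iota$ and $\iota \circ s_i$ induce isomorphic functors $\sT_1^{\otimes n} \to \sT_n$. On the Koszul complex such an isomorphism is a unit $g \in \sE_n$ which conjugates $\Lambda_n$ by $s_i$. On $\Tr \one$ it is an element of $\C[S_n] \subset A_n^0$ which conjugates $R$ by $s_i$, so it is a scalar multiple of $s_i$. By naturality for $\one \to \Kos$ this element is the image of $g$ in $\C[S_n]$. Rescaling $g$ proves the claim.

The kernel of $\Gamma \to S_n$ is $1+J$, where $J$ consists of the elements of the radical which have trivial degree and commute with $\Lambda_n$. It is filtered by the normal subgroups $1+J^i$, with vector spaces as subquotients. The higher cohomology of a finite group with such coefficients vanishes. So over any subgroup of $S_n$ a splitting exists and is unique up to conjugation by $1+J$. In particular we can choose splittings inductively so that the one for $S_{n+1}$ extends the one for $S_n$. Uniqueness over $S_n \times S_m$ gives the last statement.

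It remains to see that lifts $g_w$ of the $w \in S_n$ form a basis of $\sE_n$ over $\Lambda_n$. Put $A' = A_1^{\otimes n}$ and $K' = \Kos \otimes_R A'$, so that $\sE_n = H\Hom_{A'}(K',K)$. By Theorem \ref{thm:GHW} the algebra $A_n$ is free of finite rank over $A'$, and $A_n \otimes_{A'} R \simeq A_n^0$. So $K$ is perfect over $A'$, and $h(K)$ is the same over $A'$ as over $A_n$. The $g_w$ define a map $\bigoplus_w K' \to K$ which is an isomorphism on $h$. By Lemma \ref{lem:top}(1) it is an isomorphism.
\end{proof}

\subsection{The classification}
Let $y_i$ have degree $t^2q^{-1}$. The trivial $\Lambda_n$-module has the $S_n$-equivariant injective resolution
$$\mathcal{I}_n = \Big(\C[x_1, y_1, \dots, x_n, y_n] \otimes \Lambda_n^*, \ \sum_i (x_i \xi_i + y_i \theta_i)\Big).$$
In particular $\Ext_{\Lambda_1}(\C,\C) = \C[x,y]$. Let $\Lambda[\eta] = \Lambda[\eta_1, \dots, \eta_n]$ with $\deg \eta_i = u$ and with $S_n$ permuting the $\eta_i$.

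By Propositions \ref{prop:koszul} and \ref{prop:smash}, the modules $\mathcal{I}_n \otimes \Lambda[\eta]$ define a trace $\tau^0_u$ for any $u$. By (\ref{eq:HH}) it is $\HH$ regraded. For a monomial $f = x^my^k \ne 1$ we define two more traces by adding a term to the differential:
\begin{align*}
\tau_f^+: & \quad \sum_i f(x_i,y_i) \frac{\partial}{\partial \eta_i}, \quad \text{where } u = t^{2k-1}q^{m-k}, \\
\tau_f^-: & \quad \sum_i f(x_i,y_i) \eta_i, \quad \text{where } u = t^{1-2k}q^{k-m}.
\end{align*}
All these traces are multiplicative by Proposition \ref{prop:smash}.

\begin{Theorem}\label{thm:class}
\begin{enumerate}
\item The nonzero multiplicative weakly Markov traces are, up to isomorphism, exactly the traces $\tau^0_u$, $\tau^+_f$ and $\tau^-_f$.
\item Those with $\dim \sH_\tau(\bigcirc) < \infty$ are $\tau^+_{x^N}$, which is $\gl_N$ homology, and $\tau^-_{x^N}$, which is the homology of Cautis.
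\item The traces $\tau^-_{x^N}$ are not Markov. All the others are.
\end{enumerate}
\end{Theorem}

\begin{proof}
\emph{There are no other traces.} Let $\tau$ be nonzero, multiplicative and weakly Markov. By Theorem \ref{thm:universal} we have $V \ne 0$. For $n=2$, formula (\ref{eq:hooks}) reads $V \otimes V \cong (1+u)V$. Cancelling Poincar\'e polynomials gives $V = 1+u$.

The lowest level of $H(\sN_1)$ contains a one-dimensional submodule. So $\sN_1$ is an extension of two shifts of $\C$. It is classified by a homogeneous non-unit $f \in \Ext_{\Lambda_1}(\C,\C) = \C[x,y]$. The degrees of $x$ and $y$ are independent, so after rescaling $f$ is zero or a monomial. The subobject has degree $1$ or $u$. Therefore $\tau_1 \cong \tau'_1$, where $\tau'$ is $\tau^0_u$, $\tau^+_f$ or $\tau_f^-$ and has the same parameter $u$.

By multiplicativity, $\sN_n$ and $\sN'_n = \tau'_n(K)$ are isomorphic over $\Lambda_n$. Let $W$ be the space of maps $\sN'_n \to \sN_n$ of trivial degree in the derived category of $\Lambda_n$. It is a finite-dimensional representation of $S_n$, and $W^{S_n}$ is the space of maps over $\sE_n$. We must find an invariant isomorphism. Note that $H(\sN_n)$ and $H(\sN_n')$ are both the representation (\ref{eq:hooks}).

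If $f = 0$ then over $\Lambda_n$ both modules are sums of shifts of $\C$. So every graded linear map between their cohomologies lifts to $W$. We lift an equivariant isomorphism and average.

If $f \ne 0$ then $\Hom_{\Lambda_n}(\C, \sN'_n)$ is a Koszul complex on the regular sequence $f(x_i,y_i)$. Its cohomology is a cyclic graded module over $\Ext_{\Lambda_n}(\C,\C)$. Since $\Hom_{\Lambda_n}(\C,\cdot)$ kills no nonzero object of $D(\Lambda_n)$, the module $\sN_n'$ is indecomposable over $\Lambda_n$. Its endomorphism ring is therefore local, and the non-isomorphisms form a hyperplane in $W$. This hyperplane is $S_n$-stable, so it has a stable complement. Hence $\sN_n$ is isomorphic to $\sN'_n$ or to $\sN'_n \otimes \mathrm{sgn}$. For $n \ge 2$ the second case is excluded by (\ref{eq:hooks}), because $\Lambda^r \fh \otimes \mathrm{sgn} = \Lambda^{n-1-r} \fh$ and $u \ne 1$.

\smallskip
\emph{The Markov property.} Let $\tau$ be in our list. The degree in the $\eta_i$ filters each $\tau_n$, with associated graded $\tau^0_u$. By Proposition \ref{prop:smash} the isomorphism $\tau_{n+1}(X \boxtimes Y) \cong \tau_n(X) \otimes \tau_1(Y)$ is filtered. On the associated graded modules $R \otimes \Lambda[\eta]$ it is the obvious identification.

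In particular $M_1$ is an extension with subquotients $\C[x]$ and $u\C[x]$. As a map of complexes of $\C[x]$-modules, the connecting map is a nonzero multiple of $x^N$ if $f = x^N$. In all other cases it vanishes, for degree reasons when $k>0$. So $\sH_\tau(\bigcirc)$ is finite-dimensional exactly when $f = x^N$. Moreover, unless $\tau = \tau^-_{x^N}$, there is a triangle of filtered complexes of $\C[x]$-modules
\begin{equation}\label{eq:unit}
\C[x] \to M_1 \to u\C[x].
\end{equation}
Assume this. For $X \in \sS_n$ let $C$ be the cone of $x_n - x_{n+1}$ on $\tau_{n+1}(X \boxtimes \one_1) = \tau_n(X) \otimes M_1$, with $x_n$ acting on the right of $X$. From (\ref{eq:unit}) and (\ref{eq:skein}) we obtain two triangles, natural in $X$:
\begin{gather*}
\tau_n(X) \to C \to u\,\tau_n(X), \\
v\,\tau_{n+1}((X \boxtimes \one_1)T_n^{-1}) \to C \to \tau_{n+1}((X \boxtimes \one_1)T_n).
\end{gather*}
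Composing through $C$ gives natural maps
$$\mu_+: \tau_n(X) \to \tau_{n+1}((X \boxtimes \one_1)T_n), \qquad \mu_-: v\,\tau_{n+1}((X \boxtimes \one_1)T_n^{-1}) \to u\,\tau_n(X).$$
If $\mu_+$ is a quasi-isomorphism, then the cohomologies of the two left terms are complementary subspaces of $H(C)$. It follows that $\mu_-$ is a quasi-isomorphism as well. Since $\mu_+$ is filtered, it suffices to treat $\mu_+$ for $\tau^0_u$.

Up to regrading, $\tau^0_u$ with its K\"unneth isomorphism is $\HH$ with the usual one. This amounts to saying that $S_n \subset A^0_n$ acts on $\HH(\one) = R \otimes \Lambda[\eta]$ by permutations, which it is enough to check for $n=2$. There the factorization $\sS_2 = \bar\sS_2 \otimes \sS_1$ shows that $1$ and $\eta_1+\eta_2$ are eigenvectors with a common eigenvalue, as are $\eta_1 - \eta_2$ and $\eta_1\eta_2$. By (\ref{eq:hooks}) the eigenvalues are $1$ and $-1$.

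For $\HH$ the map $\mu_+$ is the usual Markov isomorphism (see \cite{K} or \cite[Section 5.2]{Rou}). Indeed, Hochschild cohomology in the variable $x_{n+1}$ takes $T_n$ to a contractible complex in Hochschild degree one and to $\Cone(x_n - x_{n+1})$ in Hochschild degree zero. The map $\mu_+$ is induced by the inclusion of $R_n$ into this cone. Thus every trace in the list other than $\tau^-_{x^N}$ is Markov.

\smallskip
\emph{The finite-dimensional traces.} The trace $\tau^+_{x^N}$ is $\gl_N$ homology by Theorem \ref{thm:unique}. Next let $\tau$ be the trace of Cautis, given by $(R \otimes \Lambda[\eta], \sum x_i^N \eta_i)$. It is multiplicative, and
$$\tau_n(j \bar K) \simeq \Big(\C[z] \otimes \Lambda[\eta], \ z^N \sum \eta_i\Big) \cong M_1 \otimes \bigoplus_r u^r \Lambda^r \fh.$$
By Corollary \ref{cor:coxeter} it is weakly Markov. The first part of the proof identifies it with $\tau^-_{x^N}$. This completes (1) and (2).

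Finally, suppose that this trace were Markov. Ignoring shifts, $M_n = Q_n \otimes \mathrm{sgn}$. So $x_1^N + x_2^N + x_3^N$ acts by zero on $\sH_\tau(B_1T_2)$. The variables $x_2$ and $x_3$ act equally on this space, as one sees by sliding $x_3$ through the crossing and around the trace. By $R_2$-linearity of the Markov isomorphism, $x_1^N + 2x_2^N$ would kill $\sH_\tau(B_1)$.

On the other hand, the underived trace of $B_1$ is a $2$-labelled circle with a digon, and the $2$-labelled circle is the image of $\frac12(1-s_1)$ \cite[Theorem 1.1]{GW}. Removing the digon gives
$$\sH_\tau(B_1) \cong R_2 \otimes_{R_2^{S_2}} Q_2^{S_2}.$$
The only relation of degree at most $N$ in this quotient of $R_2$ is $x_1^N + x_2^N$. This is a contradiction.
\end{proof}

\begin{Remark}
By part (3), the stabilization isomorphism for symmetric $\gl_N$ homology cannot be natural in the complex, as the argument in \cite[Section 6]{C} would make it. The obstruction concerns the module structure. It does not address the invariance of the graded vector spaces attached to links in \cite{C,RW,QRS}, which we have not used.
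\end{Remark}

\section{Examples}\label{sec:examples}

\subsection{Four strands}
The first partition which is not a hook is $(2,2)$. Corollary \ref{cor:coxeter} gives
$$v\Tr(\bar T_1 \bar T_2 \bar T_3^{-1}) \cong \bar K^{(3,1)}, \qquad v\Tr(\bar T_1 \bar T_2^{-1} \bar T_3) \cong \bar K^{(3,1)} \oplus \bar K^{(2,2)}.$$
These two braids have the same writhe and both close to the unknot. So a trace assigns them the same homology if and only if it kills $j\bar K^{(2,2)}$.

\subsection{The trefoil}
For $n=2$ we have $T_1^3 \simeq [q^2B_1 \to qB_1 \to B_1 \to R]$. In the underived trace the middle map vanishes and the left map becomes $x_1 - x_2$. It follows that
$$h(\bar T_1^3) = (1 + t^{-2}q^2) L_{(2)} \oplus t^{-2}q\, L_{(1,1)}.$$
So every weakly Markov trace has a long exact sequence of $\C[x]$-modules
$$\dots \to (1 + t^{-2}q^2)\sH_\tau(\bigcirc) \to \sH_\tau(T_1^3) \to t^{-2}qu\,\sH_\tau(\bigcirc) \to \cdots.$$
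For degree reasons the connecting map is a multiple of $x^{N-1}$ for $\gl_N$ homology. For the same reasons it is zero for $\HH$, and for the homology of Cautis when $N \ge 2$.

\section{Some remarks and questions}\label{sec:remarks}

\subsection{The possible differentials}
By Propositions \ref{prop:koszul} and \ref{prop:smash}, the endomorphisms of the trace $\HH$ on $\sS_n$ form the algebra
$$\big(\C[x,y]^{\otimes n} \otimes \End_\C \Lambda[\eta]\big)^{S_n} = \mathrm{Sym}^n\big(\C[x,y] \otimes \End_\C \C^{1|1}\big).$$
It is generated by the operators $\sum f_i \partial_{\eta_i}$, $\sum f_i \eta_i$ and $\sum f_i \eta_i \partial_{\eta_i}$, where $f_i = f(x_i,y_i)$. The maps which glue consecutive subquotients in Theorem \ref{thm:universal}(1) lie in this algebra.

The same theorem shows that $\tau^+_{x^my^k}$ categorifies the $\gl(m|k)$ specialization of the HOMFLY polynomial. For $f = y^N$ this is the specialization associated in \cite{DGR} with the differentials of negative index. In \cite[Section 8]{C} a further family of differentials is proposed, built from the forms $\sum d(x_i^N)$. By Theorem \ref{thm:class}, any finite-dimensional multiplicative Markov trace obtained in this way has to be a Khovanov--Rozansky homology.

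\subsection{The hypotheses}
Our traces are homotopy coherent, which is more than is required in \cite[Definition 4.2]{Rou}. We have shown that Hochschild homology generates all weakly Markov traces of finite type. We have not constructed an initial object among traces equipped with coherent Markov isomorphisms, and it would be interesting to do so. Characteristic zero is used throughout, beginning with the decomposition of $K$. We do not know whether there are further Markov traces in positive characteristic.

\begin{thebibliography}{BPRW}

\bibitem[BPRW]{BPRW}
A. Beliakova, K. Putyra, L.-H. Robert and E. Wagner, A proof of Dunfield--Gukov--Rasmussen conjecture; \textsf{arXiv:2210.00878}

\bibitem[BT]{BT}
R. Bezrukavnikov and K. Tolmachov, Monodromic model for Khovanov--Rozansky homology; \textsf{arXiv:2008.11379}

\bibitem[C]{C}
S. Cautis, Remarks on coloured triply graded link invariants, \textit{Algebr. Geom. Topol.} \textbf{17} (2017), 3811--3836.

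\bibitem[DGR]{DGR}
N. Dunfield, S. Gukov and J. Rasmussen, The superpolynomial for knot homologies, \textit{Experiment. Math.} \textbf{15} (2006), 129--159; \textsf{arXiv:math/0505662}

\bibitem[GGS]{GGS}
E. Gorsky, S. Gukov and M. Sto\v{s}i\'{c}, Quadruply-graded colored homology of knots; \textsf{arXiv:1304.3481}

\bibitem[GHW]{GHW}
E. Gorsky, M. Hogancamp and P. Wedrich, Derived traces of Soergel categories, \textit{Int. Math. Res. Not.} (2022); \textsf{arXiv:2002.06110}

\bibitem[GW]{GW}
E. Gorsky and P. Wedrich, Evaluations of annular Khovanov--Rozansky homology, \textit{Math. Z.} \textbf{303} (2023); \textsf{arXiv:1904.04481}

\bibitem[HL]{HL}
Q. P. Ho and P. Li, Graded character sheaves, HOMFLY-PT homology, and Hilbert schemes of points on $\C^2$; \textsf{arXiv:2305.01306}

\bibitem[J]{J}
V. Jones, Hecke algebra representations of braid groups and link polynomials, \textit{Ann. of Math.} \textbf{126} (1987), 335--388.

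\bibitem[K]{K}
M. Khovanov, Triply-graded link homology and Hochschild homology of Soergel bimodules, \textit{Internat. J. Math.} \textbf{18} (2007), 869--885; \textsf{arXiv:math/0510265}

\bibitem[KR1]{KR1}
M. Khovanov and L. Rozansky, Matrix factorizations and link homology, \textit{Fund. Math.} \textbf{199} (2008), 1--91.

\bibitem[KR2]{KR2}
M. Khovanov and L. Rozansky, Matrix factorizations and link homology II, \textit{Geom. Topol.} \textbf{12} (2008), 1387--1425.

\bibitem[Lu]{Lu}
J. Lurie, \textit{Higher Algebra}, 2017.

\bibitem[MW]{MW}
M. Mackaay and B. Webster, Categorified skew Howe duality and comparison of knot homologies, \textit{Adv. Math.} \textbf{330} (2018), 876--945.

\bibitem[OR]{OR}
A. Oblomkov and L. Rozansky, Matrix factorizations and $\gl(m|k)$-quantum invariants; \textsf{arXiv:2212.02665}

\bibitem[QRS]{QRS}
H. Queffelec, D. Rose and A. Sartori, Annular evaluation and link homology; \textsf{arXiv:1802.04131}

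\bibitem[Ra]{Ra}
J. Rasmussen, Some differentials on Khovanov--Rozansky homology, \textit{Geom. Topol.} \textbf{19} (2015), 3031--3104; \textsf{arXiv:math/0607544}

\bibitem[RW]{RW}
L.-H. Robert and E. Wagner, Symmetric Khovanov--Rozansky link homologies, \textit{J. \'Ec. polytech. Math.} \textbf{7} (2020), 573--651.

\bibitem[Rou]{Rou}
R. Rouquier, Khovanov--Rozansky homology and 2-braid groups; \textsf{arXiv:1203.5065}

\bibitem[St]{St}
R. Stanley, \textit{Enumerative Combinatorics}, Vol. 2, Cambridge University Press, 1999.

\bibitem[Tri]{Tri}
M.-T. Trinh, From the Hecke category to the unipotent locus; \textsf{arXiv:2106.07444}

\end{thebibliography}
\end{document}
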